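\documentclass[reqno]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Bessel processes with infinitely many particles]{Limit theorems for multivariate Bessel processes with infinitely many particles:\\ arbitrary starting points and the Pearcey limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bessel process of type $A_{N-1}$ with multiplicity $k$ is Dyson's Brownian motion with $\beta=2k$. We prove that, for every $k\in]0,\infty]$, these processes converge as $N\to\infty$ whenever the normalized characteristic polynomials of their starting points converge. The limit is the unique strong solution of an infinite system of SDEs. It can be started from every function in the Laguerre--P\'olya class, it has an explicit deterministic lifetime, and it depends continuously on the start and on $k$. We deduce pathwise uniqueness for the infinite Dyson model under the single growth condition $\sum_j(1+x_j^2)^{-1}<\infty$, and a freezing central limit theorem with explicit covariances in which $k$ and $N$ grow at arbitrary relative speed. Finally we construct the Pearcey process for all $\beta>0$ and show that it is the universal limit when a gap between two groups of particles closes.
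\end{abstract}

\maketitle

\section{Introduction}

A Bessel process of type $A_{N-1}$ models $N$ Calogero-Moser-Sutherland particles on the line which diffuse and repel each other with a strength $k>0$; see \cite{RV} for a survey. In random matrix theory it is known as Dyson's Brownian motion with $\beta=2k$. For fixed $N$, the freezing limit $k\to\infty$ is well understood by \cite{DE}, \cite{V}, \cite{VW1}, \cite{NTW}. Andraus and Voit \cite{AV} proved the freezing central limit theorem for arbitrary starting points, diagonalized its covariance matrix, and studied the middle and the rightmost particle when first $k$ and then $N$ tends to infinity. This study was continued in \cite{AHV} and \cite{GK}. Behind it lies a more basic question. What is the limit for $N\to\infty$ if the system is not frozen first and the start is arbitrary, and do the two limits commute?

The difficulty is that the force $\sum_{j\ne i}(x_i-x_j)^{-1}$ does not converge absolutely in an infinite system. Equilibrium dynamics were constructed by Spohn \cite{Sp} for $\beta=2$. Osada \cite{O} and Osada and Tanemura \cite{OT} solved the infinite SDE for $\beta=1,2,4$ and almost all starting points with respect to the equilibrium, and Suzuki \cite{Su} constructed Dirichlet forms for all $\beta$. For $\beta=2$, Katori and Tanemura \cite{KT} reached a large class of deterministic starting points through determinantal formulas built from entire functions. The closest result for general $\beta$ which we know is due to Tsai \cite{Ts}. He proved strong existence, uniqueness and convergence of finite systems for $\beta\ge1$ and configurations whose density is constant up to power-law corrections. At the edge, the Airy$_\beta$ line ensemble was constructed and characterized in \cite{GXZ} and \cite{HZ}.

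In Section 2 we answer the question for all $k\in]0,\infty]$, with no assumption on a density. If the polynomials $\prod_j(z-x_j^N)$ of the starting points converge after normalization, then the Bessel processes converge. The possible limits of these polynomials form the Laguerre--P\'olya class, and we obtain a Markov process on this whole class. It lives forever unless the initial function has a Gaussian factor $e^{-\gamma z^2/2}$, in which case it explodes exactly at time $1/\gamma$. The configurations which occur are all those with $\sum_j(1+x_j^2)^{-1}<\infty$. This condition cannot be weakened, since otherwise even the difference of the forces on two particles is infinite. In Section 3 we show that it also suffices for pathwise uniqueness in the usual infinite Dyson model. In Section 4 we prove that the limits $k\to\infty$ and $N\to\infty$ commute on the level of fluctuations, and we compute the covariances.

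Section 5 contains the main application. Besides the bulk and the edge there is a third generic local regime, which appears when two groups of particles meet. For $\beta=2$ its limit is the Pearcey process \cite{BH}, \cite{TW}. Universality of this regime for Hermitian and real symmetric matrices was proved in \cite{EKS} and \cite{CEKS}. We are not aware of a construction for general $\beta$. We prove that the limit exists for every $\beta\in]0,\infty]$ and does not depend on the starting points.

The proof of the main theorem has two ingredients. We add the value of the Stieltjes transform at $\ii$ to the state, and we use the coordinates $x_j/\sqrt{1+x_j^2}$. In these variables the drift satisfies a one-sided Lipschitz bound in $\ell^2$ which is uniform in $N$ (Lemma \ref{mono}). Related enlarged state spaces were used by Assiotis and Mirsajjadi \cite{AM} for a different system with $\beta=2$, and \cite{HZ} describes infinitely many particles as the poles of an evolving Stieltjes transform. In Section 5 we also use the method of characteristics of \cite{HL}, \cite{AH}, and the coupling of two systems by a common noise as in \cite{BEYY}, \cite{CEKS}. We do not treat the other root systems.

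\section{A limit theorem for $N\to\infty$ with arbitrary starting points}

Let $(X_{t,k})_{t\ge0}$ be the Bessel process on $C_N^A=\{x\in\R^N: x_1\ge\ldots\ge x_N\}$, and put $\sigma:=k^{-1/2}$. Then $X(t):=X_{t/k,k}$ solves
\begin{equation}\label{sde}
dX_i=\sigma\,dB_i+\sum_{j\ne i}\frac{dt}{X_i-X_j}
\end{equation}
with independent Brownian motions $B_i$. We include the frozen case $k=\infty$, $\sigma=0$. For each start in $C_N^A$ there is a unique strong solution in $C_N^A$, and the functions $1/(X_i-X_j)$ are locally integrable in time; see \cite{CL}, and \cite{VW2} for $\sigma=0$. Collisions do occur for $k<1/2$.

We embed all chambers into one space. For $x\in[-\infty,\infty]$ let
$$\omega(x):=\frac1{1+x^2},\qquad \psi(x):=\frac{x}{\sqrt{1+x^2}},\qquad\text{so that}\quad \omega=1-\psi^2,\quad\psi'=\omega^{3/2}.$$
A \emph{state} is a pair $\xi=(x,m)$. Here $x=(x_i)_{i\in\Z}$ is a nonincreasing sequence in $[-\infty,\infty]$ with $x_i\to\mp\infty$ for $i\to\pm\infty$, and $m=a+\ii b$ is a complex number with
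$$\gamma(\xi):=b-\sum_j\omega(x_j)\ge0 .$$
The finite entries of $x$ are the particles, and sums of interaction terms run over these only. The set $\cC$ of all states carries the metric
$$d(\xi,\tilde\xi)^2:=\sum_i(\psi(x_i)-\psi(\tilde x_i))^2+|m-\tilde m|^2 .$$
It is finite since $1-|\psi|\le\omega$. By Fatou's lemma, $\cC$ is a closed subset of a separable affine Hilbert space. The Stieltjes transform of a state is
\begin{equation}\label{S}
S(z):=a+\gamma z+\sum_j\Bigl(\frac1{x_j-z}-x_j\omega(x_j)\Bigr)=a+bz+(1+z^2)\sum_j\frac{\omega(x_j)}{x_j-z}.
\end{equation}
For $\im z>0$ we have
\begin{equation}\label{Sfacts}
S(\ii)=m,\qquad |S'(z)|\le\gamma+\sum_j\frac1{|x_j-z|^{2}}=\frac{\im S(z)}{\im z},\qquad \lim_{L\to\infty}\frac{S(\ii L)}L=\ii\gamma .
\end{equation}
With $u_j:=(z-\ii)/(x_j-\ii)$, the entire function
\begin{equation}\label{f}
f_\xi(z):=e^{-m(z-\ii)-S'(\ii)(z-\ii)^2/2}\prod_j(1-u_j)e^{u_j+u_j^2/2}
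\end{equation}
satisfies $f_\xi(\ii)=1$ and $-f_\xi'/f_\xi=S$. Up to constant factors, these are precisely the nonzero functions of the Laguerre--P\'olya class.

A point $x\in C_N^A$ becomes a \emph{Bessel state} if we give its entries $N$ consecutive labels, put all other entries at $\pm\infty$, and set $m=\sum_j(x_j-\ii)^{-1}$. Then $S(z)=\sum_j(x_j-z)^{-1}$ and $f_\xi(z)=\prod_j(z-x_j)/(\ii-x_j)$.

\begin{lemma}\label{top}
\begin{enumerate}
\item[\rm(1)] The sets $\{\xi: |m|\le R,\ x_0\ge-R,\ x_1\le R\}$ are compact.
\item[\rm(2)] Let $|\varphi'|\le\omega^2$ and $\varphi(\pm\infty)=0$. If $b,\tilde b\le R$ and $d(\xi,\tilde\xi)\le1$, then
$|\sum_j\varphi(x_j)-\sum_j\varphi(\tilde x_j)|\le\sqrt{R+1}\; d(\xi,\tilde\xi)$.
In particular $S(z)$ and its derivatives are locally Lipschitz functions of $\xi$.
\item[\rm(3)] Let $x^N\in C_N^A$. The polynomials $\prod_j(z-x^N_j)/(\ii-x^N_j)$ converge locally uniformly if and only if the Bessel states converge in $\cC$ for a suitable choice of labels.
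\end{enumerate}
\end{lemma}

\begin{proof}
In (1), at most $R(1+r^2)$ particles lie in $[-r,r]$. Hence $|\psi(x_i)+\operatorname{sgn} i|\le C_R/|i|$, which gives compactness in $\ell^2$.

For (2), join $\psi(x)$ and $\psi(\tilde x)$ by a segment. On it $\sum_j\omega\le R+1/4$. As $|d\varphi/d\psi|\le\sqrt\omega$, the Cauchy--Schwarz inequality gives the claim.

In (3), convergence of the states implies that $\sum_j|u_j|^3$ has uniformly small tails, so the functions \eqref{f} converge. Conversely, let the polynomials tend to $f$. Choose $u\in\R$ with $f(u)\ne0$ and labels with $x_0^N>u\ge x_1^N$. By (1) the states are relatively compact. Every limit point has $S=-f'/f$ and $x_0>u>x_1$, and this determines it.
\end{proof}

We write $\omega_j=\omega(x_j)$ and define the force on the $i$-th particle as
\begin{align}\label{D}
D_i(\xi):={}&\sum_{j\ne i}\Bigl(\frac1{x_i-x_j}+x_j\omega_j\Bigr)+x_i\omega_i-a-\gamma x_i\\
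={}&\sum_{j\ne i}\frac{\omega_j}{\omega_i\,(x_i-x_j)}+2x_i\omega_i-a-bx_i .\notag
\end{align}
For a Bessel state this is the drift in \eqref{sde}. A \emph{solution} is a continuous adapted $\cC$-valued process $\Xi_t=(X(t),m_t)$ whose infinite entries stay constant, whose particles stay finite with $1/(X_i-X_j)$ locally integrable, and which satisfies
\begin{align}
dX_i&=\sigma\,dB_i+D_i(\Xi_t)\,dt,\label{eqX}\\
dS_t(z)&=\Bigl(S_tS_t'+\frac{\sigma^2-1}2S_t''\Bigr)(z)\,dt-\sigma\sum_j\frac{dB_j}{(X_j-z)^2}\label{eqS}
\end{align}
for all particles $i$ and for $z=\ii$. Thus \eqref{eqS} is the equation for $m_t$. All solutions below are driven by the same family $(B_i)_{i\in\Z}$. Our main result is the following.

\begin{theorem}\label{main}
Let $k\in]0,\infty]$, $\xi\in\cC$, $\gamma:=\gamma(\xi)$, and $1/0:=\infty$.
\begin{enumerate}
\item[\rm(1)] There is a strong solution $\Xi$ on $[0,1/\gamma[$ with $\Xi_0=\xi$, and it is pathwise unique. It satisfies $\gamma(\Xi_t)=\gamma/(1-\gamma t)$, so it cannot be continued further. For a Bessel state it is the process \eqref{sde}.
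\item[\rm(2)] Let $\xi^n\to\xi$, $k_n\to k$, and $T<1/\gamma$. Then the corresponding solutions satisfy
$$\sup_{t\le T}d(\Xi^n_t,\Xi_t)=O\bigl(d(\xi^n,\xi)+|k_n^{-1/2}-k^{-1/2}|\bigr)\quad\text{in probability.}$$
\end{enumerate}
In particular, if $x^N\in C_N^A$ and $\prod_j(z-x_j^N)/(\ii-x_j^N)$ converges locally uniformly, then the limit is some $f_\xi$, and the suitably labelled processes \eqref{sde} with starting points $x^N$ and multiplicities $k_N\to k$ converge to $\Xi$.
\end{theorem}

By uniqueness and continuity, the solutions form a Markov process. For the proof we need four preparations. Put
$$F(x,y):=\frac{\sqrt{\omega(x)}\;\omega(y)}{x-y},$$
and $F:=0$ if $x$ or $y$ is infinite. By \eqref{D} and It\^o's formula, $s_i:=\psi(X_i)$ satisfies
\begin{align}\label{eqs}
ds_i={}&\sigma(1-s_i^2)^{3/2}dB_i+\sum_{j\ne i}F(X_i,X_j)\,dt\\
&+\Bigl((2-\tfrac32\sigma^2)s_i(1-s_i^2)^2-a(1-s_i^2)^{3/2}-bs_i(1-s_i^2)\Bigr)dt .\notag
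\end{align}
This also holds for the infinite entries. The next inequality is the key step.

\begin{lemma}\label{mono}
Let $x\ge y$ and $\tilde x\ge\tilde y$ in $[-\infty,\infty]$, with equality only at infinite values. Put $\Delta_x:=\psi(x)-\psi(\tilde x)$ and $\bar\omega_x:=\frac12(\omega(x)+\omega(\tilde x))+\frac16\Delta_x^2$, and likewise for $y$. Then
$$\Delta_x\bigl(F(x,y)-F(\tilde x,\tilde y)\bigr)+\Delta_y\bigl(F(y,x)-F(\tilde y,\tilde x)\bigr)\le\tfrac52\bigl(\bar\omega_y\Delta_x^2+\bar\omega_x\Delta_y^2\bigr).$$
\end{lemma}

\begin{proof}
The left side vanishes if $x=\tilde x$ is infinite, if $y=\tilde y$ is infinite, or if $x=y$ and $\tilde x=\tilde y$. In all other cases we join the two pairs by a segment in the coordinates $\psi$. Its interior points are finite and off the diagonal, and $F$ is continuous along it up to the endpoints. The means of $\omega$ along the segment are $\bar\omega_x$ and $\bar\omega_y$. Let $Q$ be the derivative of $\Delta_xF(x,y)+\Delta_yF(y,x)$ along the segment at an interior point, which we again call $(x,y)$. It suffices to prove
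$$Q\le\tfrac52\bigl(\omega(y)\Delta_x^2+\omega(x)\Delta_y^2\bigr).$$

Let $g=\sqrt{\omega(x)}$, $h=\sqrt{\omega(y)}$, $p=\Delta_x/g^2$, and $q=\Delta_y/h^2$. The velocities of $x$ and $y$ are $p/g$ and $q/h$. Moreover,
$$\partial_xF(x,y)=-\frac{gh^2}{(x-y)^2}-\frac{xg^3h^2}{x-y},\qquad \partial_yF(x,y)=\frac{gh^2}{(x-y)^2}-\frac{2ygh^4}{x-y}.$$
Adding the terms with $x$ and $y$ exchanged, we get
\begin{align*}
\frac{Q}{g^2h^2}&=-\frac{(p-q)^2}{(x-y)^2}+\frac{(g-h)^2\,pq}{gh(x-y)^2}-\frac{xg^2p^2-yh^2q^2}{x-y}+2gh\,pq\\
&=-\frac{(p-q)^2}{(x-y)^2}-\frac{p-q}{x-y}\,(xg^2p+yh^2q)\\
&\quad+\Bigl(\frac{(g-h)^2}{gh(x-y)^2}-(1-xy)g^2h^2+2gh\Bigr)pq .
\end{align*}
The first two terms together are at most $\frac14(xg^2p+yh^2q)^2\le\frac12(g^2p^2+h^2q^2)$. Since $|g-h|\le gh|x-y|$ and $|1-xy|\le1/(gh)$, the last term is at most $4gh|pq|\le2(g^2p^2+h^2q^2)$. Finally $g^2h^2(g^2p^2+h^2q^2)=h^2\Delta_x^2+g^2\Delta_y^2$.
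\end{proof}

To sum this inequality over infinitely many pairs, we control the interaction across a label $p$,
$$J_p:=\int_0^T\sum_{j\le p<l}\bigl(|F(X_j,X_l)|+|F(X_l,X_j)|\bigr)\,dt .$$
From now on all $\sigma$ lie in a fixed interval $[0,\sigma_0]$, and constants may depend on $\sigma_0$.

\begin{lemma}\label{flux}
Let $\Xi$ be a solution on $[0,T]$ with start $(x,m)$.
\begin{enumerate}
\item[\rm(1)] For each $p$,
$$J_p\le2\sum_{j\le p}(1-\psi(x_j))+C\int_0^T(1+|m_t|)\sum_{j\le p}\omega_j\,dt+2\sigma\Bigl|\sum_{j\le p}\int_0^T\psi'(X_j)\,dB_j\Bigr| .$$
Moreover $J_p\to0$ in probability for $p\to\pm\infty$.
\item[\rm(2)] The process $\gamma_t:=\gamma(\Xi_t)$ satisfies $d\gamma_t=\gamma_t^2\,dt$.
\end{enumerate}
\end{lemma}

\begin{proof}
The path of $\Xi$ is compact, so only finitely many particles visit a given bounded set. Let $\varphi\in C^2(\R)$ vanish near $+\infty$. Put $G:=\varphi'/\omega^2$ and $\mathcal L\varphi:=\frac12\sigma^2\varphi''+(2x\omega-a-bx)\varphi'$. By \eqref{D},
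\begin{align}\label{ito}
d\sum_{j\le p}\varphi(X_j)={}&\sigma\sum_{j\le p}\varphi'(X_j)\,dB_j+\sum_{j\le p}\mathcal L\varphi(X_j)\,dt\\
&+\sum_{j<l\le p}\omega_j\omega_l\frac{G(X_j)-G(X_l)}{X_j-X_l}\,dt+\sum_{j\le p<l}\frac{\omega_j\omega_l\,G(X_j)}{X_j-X_l}\,dt .\notag
\end{align}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,\infty[$. We use $\varphi=(\psi-1)\chi(x/R)$ and $\varphi=\omega\,\chi(|x|/R)$. In both cases $|G'|\le C$ and $|\varphi''|+(1+|x|)|\varphi'|\le C\omega$, uniformly in $R\ge1$.

For the first choice, $\varphi\le0$, and the terms of the last sum in \eqref{ito} are nonnegative and tend to $F(X_j,X_l)$ as $R\to\infty$. Fatou's lemma and $|F(x,y)+F(y,x)|\le\omega(x)\omega(y)$ give the bound in (1). It tends to $0$ for $p\to-\infty$ by dominated convergence. The case $p\to+\infty$ follows by reflection.

For the second choice we may take $p=\infty$, and $G$ tends to $-2x$. Dominated convergence shows that $b_0:=\sum_j\omega_j$ satisfies
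\begin{align}\label{b0}
db_0={}&\sigma\sum_j\omega'(X_j)\,dB_j\\
&+\Bigl(2bb_0-b_0^2+2\sum_j(aX_j-b)\omega_j^2+\frac{\sigma^2-1}2\sum_j\omega''(X_j)\Bigr)dt.\notag
\end{align}
Here we used $\omega''=6\omega^2-8\omega^3$. Since $S'(\ii)=b+2\ii\sum_j(x_j+\ii)\omega_j^2$, the imaginary part of \eqref{eqS} is the same equation for $b$, with $b^2$ in place of $2bb_0-b_0^2$. Subtraction gives (2).
\end{proof}

\begin{proposition}\label{stab}
Let $\Xi,\tilde\Xi$ be solutions on $[0,T]$ with parameters $\sigma,\tilde\sigma$ and deterministic starts, and put $d_t:=d(\Xi_t,\tilde\Xi_t)$. For $R\ge1$ and $0<\lambda\le1$,
$$P\Bigl(\sup_{t\le T}d_t\ge\lambda,\ \sup_{t\le T}\,(|m_t|\vee|\tilde m_t|)<R\Bigr)\le C_{R,T}\,\frac{d_0^2+(\sigma-\tilde\sigma)^2}{\lambda^2}.$$
\end{proposition}

\begin{proof}
We stop when $d_t\ge\lambda$ or $|m_t|\vee|\tilde m_t|\ge R$. With $\Delta_i:=s_i-\tilde s_i$, we apply It\^o's formula to $\sum_{|i|\le n}\Delta_i^2+|m-\tilde m|^2$.

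Apart from $F$, the functions of $s_i$ in \eqref{eqs} are Lipschitz on $[-1,1]$ and bounded by $C\omega_i$. Their contribution to the drift, including the quadratic variation, is therefore at most $C(d_t^2+(\sigma-\tilde\sigma)^2)$. The same holds for the equation for $m$. Indeed, $S'(\ii)$ and $S''(\ii)$ are bounded and Lipschitz by Lemma \ref{top}(2), and $(x-\ii)^{-2}$ is bounded by $\omega(x)$ and is $2$-Lipschitz as a function of $\psi(x)$.

By Lemma \ref{mono}, the terms $F$ with $|i|,|j|\le n$ contribute at most $5(R+1)d_t^2$ for almost all $t$. The time integral of the terms with $|i|\le n<|j|$ is at most $4(J_n+J_{-n-1}+\tilde J_n+\tilde J_{-n-1})$, which tends to $0$. Letting $n\to\infty$, we find a martingale $M$ such that
\begin{equation}\label{gron}
d_t^2-M_t-C_R\int_0^t\bigl(d_u^2+(\sigma-\tilde\sigma)^2\bigr)\,du\quad\text{is nonincreasing}
\end{equation}
up to the stopping time. The inequalities of Gronwall and Markov finish the proof.
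\end{proof}

Let $\cC_0$ be the set of states with finitely many particles. For them, $S(z)=\alpha+\gamma z+\sum_j(x_j-z)^{-1}$ with some $\alpha\in\R$, and a solution can be written down. Let $Y$ solve \eqref{sde} with start $x$ and with the Brownian motions $\hat B_i(t/(1-\gamma t)):=\int_0^t(1-\gamma u)^{-1}dB_i(u)$. For $t<1/\gamma$ put
\begin{equation}\label{lens}
X_i(t):=(1-\gamma t)\,Y_i\Bigl(\frac t{1-\gamma t}\Bigr)-\alpha t,\qquad S_t(z):=\frac{\alpha+\gamma z}{1-\gamma t}+\sum_j\frac1{X_j(t)-z}.
\end{equation}
It\^o's formula gives \eqref{eqX}, and it gives \eqref{eqS} for every nonreal $z$. Bessel states are the case $\alpha=\gamma=0$.

\begin{lemma}\label{apriori}
Let $\xi\in\cC$, $T<1/\gamma(\xi)$, and $\varepsilon>0$. There are $R<\infty$ and an open neighbourhood $U$ of $\xi$ on which $\gamma<1/T$, such that $P(\sup_{t\le T}|m_t|>R)\le\varepsilon$ for all solutions \eqref{lens} with start in $U\cap\cC_0$.
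\end{lemma}

\begin{proof}
Let $L\ge1$ and $q_t:=S_t(\ii L)/L$. By \eqref{eqS} and \eqref{Sfacts},
$$|q_t|\le|q_0|+\int_0^t|q_u|^2\,du+\frac{|\sigma^2-1|}{L^2}\int_0^t|q_u|\,du+|M_t|,$$
where the local martingale $M$ has quadratic variation at most $\sigma^2L^{-4}\int_0^t|q_u|\,du$. Choose $\gamma(\xi)<g'<g<1/T$. For large $L$, the open set $U:=\{|S(\ii L)|<g'L\}$ contains $\xi$, and $\gamma<g'$ on $U$. We stop when $|q_t|$ reaches $1+g/(1-gT)$. If $L$ is large, the last two terms stay below $g-g'$ with probability at least $1-\varepsilon$. On this event $|q_t|\le g+\int_0^t|q_u|^2du$. Hence $|q_t|\le g/(1-gt)$, and we do not stop before $T$. Finally, \eqref{Sfacts} gives $|m_t|\le L|S_t(\ii L)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Uniqueness follows from Proposition \ref{stab}, and the formula for $\gamma(\Xi_t)$ from Lemma \ref{flux}(2).

For existence, move the entries of $x$ with $|i|>n$ to $\pm\infty$ and keep $a$ and $\gamma$. This gives states in $\cC_0$ which tend to $\xi$. By Lemma \ref{apriori} and Proposition \ref{stab}, their solutions $\Xi^n$ converge in probability, uniformly on $[0,T]$ for each $T<1/\gamma$, to a continuous adapted process $\Xi$. The infinite entries of $x$ stay constant. Equation \eqref{eqS} at $z=\ii$ passes to the limit since its coefficients are locally Lipschitz.

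We next show that a particle $i$ stays finite. In the $n$-th system let $I:=\{j\ge i: X_j>0\}$ and $V:=\sum_{j\in I}X_j^2$. The drift of $V$ is $\sum_{j\in I}(\sigma^2+2X_jD_j)$. In the first form of \eqref{D}, the contribution of a particle $l$ to $X_jD_j$ is
$$X_j\Bigl(\frac1{X_j-X_l}+X_l\omega_l\Bigr)=\frac{X_j(1+X_jX_l)\,\omega_l}{X_j-X_l}.$$
This is negative for $l<i$, and at most $\omega_l$ for $X_l\le0$. For $l\in I$, the singular parts of the pairs $(j,l)$ and $(l,j)$ add up to $1$. So the drift is at most $C(1+V)$, where $C$ depends only on bounds for $|I|$ and $|m|$. The suprema of $|I|$ and $|m|$ over $[0,T]$ are tight in $n$, because $\Xi^n$ converges. Hence $\sup_{t\le T}X_i^n(t)$ is tight from above. The lower bound is symmetric.

It remains to verify \eqref{eqX}. By the preceding bound and Lemma \ref{flux}(1), the integrals $\int_0^T|D_i(\Xi^n_t)|\,dt$ and $\int_0^T|X^n_i-X^n_j|^{-1}dt$ are tight. Therefore $1/(X_i-X_j)$ is integrable, and
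$$K_i(t):=X_i(t)-x_i-\sigma B_i(t)-\int_0^tD_i(\Xi_u)\,du$$
is continuous and of finite variation. We show $K_i=0$ by the local time argument of \cite{CL}. In $D_p+\ldots+D_q$ the singular terms inside the block cancel. Thus $dK_p+\ldots+dK_q=0$ on the open set of times where $X_{p-1}>X_p$ and $X_q>X_{q+1}$. Next, the semimartingale $Y:=X_j-X_{j+1}\ge0$ satisfies $\int d\langle Y\rangle/Y<\infty$. By the occupation formula its local time at $0$ vanishes, and Tanaka's formula gives $\mathbf 1_{\{Y=0\}}dY=0$. As $\{Y=0\}$ is a Lebesgue null set, $dK_j=dK_{j+1}$ on it. Now consider the times at which the particles at the position $X_i$ are exactly $p,\ldots,q$. On this set the measures $dK_p,\ldots,dK_q$ are equal and have sum zero. Hence $K_i=0$, and (1) is proved.

By approximation, Lemma \ref{apriori} now holds for all starts in $U$. Together with Proposition \ref{stab} this gives (2). The last assertion follows from Lemma \ref{top}(3).
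\end{proof}

We apply the theorem to the two cases considered in \cite{AV}, now for finite $k$.

\begin{corollary}\label{sineairy}
Let $\beta=2k\in]0,\infty[$, and let $X$ solve \eqref{sde} with start in $0\in C_N^A$. For $N\to\infty$, the following systems converge in law to the particles of solutions of \eqref{eqX}, \eqref{eqS} with $\gamma=0$.
\begin{enumerate}
\item[\rm(1)] The middle particles $X_i(N+t)$, $t\ge0$, relabelled such that $X_0(N)>0\ge X_1(N)$. At each time the limit is the $\mathrm{Sine}_\beta$ process of density $1/\pi$.
\item[\rm(2)] The rightmost particles $X_i(N^{1/3}+t)-2N^{2/3}-N^{1/3}t$, $t\ge0$. The limit starts from the $\mathrm{Airy}_\beta$ process.
\end{enumerate}
\end{corollary}

\begin{proof}
The vector $X(t)/(2\sqrt{Nt})$ is a $\beta$-Hermite ensemble with limiting support $[-1,1]$. The configurations at fixed times converge by \cite{VV} and \cite{RRV}. Both systems have the form \eqref{lens}, with $\gamma=0$ and $\alpha=0$ or $\alpha=N^{1/3}$. The local law \cite[Theorem 1.1]{BMP} gives $E|S_0(\ii L)-S^*(\ii L)|^2\le C/L^2+o(1)$ for each $L$ as $N\to\infty$, where $S^*(z)=\ii$ in (1) and $S^*(z)=\sqrt z$ in (2). By Lemma \ref{top}(1), the initial states are tight. In every limit, $(S-S^*)(\ii L)\to0$ in probability for $L\to\infty$. This forces $\gamma=0$ and determines $a$ from the particles. So the initial states converge in law, and Theorem \ref{main} applies.
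\end{proof}

Up to scaling and a parabola, the limit in (2) is the Airy$_\beta$ line ensemble of \cite{GXZ}, \cite{HZ}, where convergence to it was first proved. The corollary identifies it as a strong solution for all $\beta>0$.

\section{The infinite Dyson model}

In the literature, the infinite model is written as \eqref{sde} with some summation rule, for instance symmetric in the labels \cite{Ts} or in the distances \cite{O}, \cite{OT}. These rules all give drifts $\delta_i$ with
\begin{equation}\label{rel}
\delta_i-\delta_l=\sum_j\Bigl(\frac{\mathbf 1_{j\ne i}}{Y_i-Y_j}-\frac{\mathbf 1_{j\ne l}}{Y_l-Y_j}\Bigr).
\end{equation}
For distinct particles this series converges if and only if $\sum_j\omega(Y_j)<\infty$. We show that \eqref{rel} determines the process up to a common translation, without any equation for $m$.

\begin{theorem}\label{isde}
Let $k\in]0,\infty]$, and let $\Xi=(X,m)$ be the solution with start $(x,m_0)$, where $\gamma=0$. Let $(Y_i)$ be continuous, adapted and ordered real processes, indexed by the particles of $x$, with $Y_i(0)=x_i$. Assume that $\sum_j\omega(Y_j)$ is locally bounded in time, that the $1/(Y_i-Y_j)$ are locally integrable, and that $dY_i=\sigma\,dB_i+\delta_i\,dt$ with drifts satisfying \eqref{rel}. Then there is an absolutely continuous process $c$ with
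$$Y_i(t)=X_i(t)+c(t)\quad\text{for all $i$ and $t$.}$$
In particular, pathwise uniqueness holds in this class for every summation rule which depends only on the differences $Y_i-Y_j$ and gives \eqref{rel}.
\end{theorem}

\begin{proof}
By \eqref{rel}, $\delta_i$ is given by \eqref{D} with $\gamma=0$ and with an adapted, locally integrable process $a=a^Y_t$. Solve the ordinary differential equation
$$c'(t)=\re S_t(\ii-c(t))-a^Y_t,\qquad c(0)=0,$$
up to its explosion time, where $S_t$ belongs to $\Xi$. Translating a state by $c$ replaces $S(z)$ by $S(z-c)$ and preserves the $D_i$. Hence the drift of $X+c$ is also given by \eqref{D} with $\gamma=0$ and $a=a^Y_t$.

By Lemma \ref{top}(1), the paths of $\psi(Y)$ and $\psi(X+c)$ are continuous in $\ell^2$. The proofs of Lemma \ref{flux}(1) and of \eqref{b0} use only \eqref{eqX} and the integrability of $a$. So they apply to both systems, and in both $b=\sum_j\omega_j$ satisfies the imaginary part of \eqref{eqS}. The real parts of the two parameters $m$ agree. The proof of Proposition \ref{stab} therefore yields \eqref{gron} with $C_R(1+|a^Y_u|)\,du$ in place of $C_R\,du$, as long as $d_t\le 1$ and both values of $b$ are at most $R$. Thus $d_t^2\exp(-C_R\int_0^t(1+|a^Y_u|)du)$ is a nonnegative local supermartingale which starts at $0$. We conclude that $Y=X+c$, which also shows that $c$ does not explode.

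Two solutions for the same rule now have the same differences. Hence they have the same drifts, and they coincide.
\end{proof}

The following comparison will be needed in Section 5. We call two states with $\gamma=0$ and only finite entries \emph{aligned} if $v_j:=x_j-\tilde x_j$ is bounded and $(S-\tilde S)(\ii L)\to0$ for $L\to\infty$. By \eqref{S} and dominated convergence, the last condition means $a-\tilde a=\sum_j(x_j\omega_j-\tilde x_j\tilde\omega_j)$. For aligned states with distinct particles we thus have
\begin{equation}\label{diff}
D_i(\xi)-D_i(\tilde\xi)=-\sum_{j\ne i}\frac{v_i-v_j}{(x_i-x_j)(\tilde x_i-\tilde x_j)},
\end{equation}
and all denominators are positive.

\begin{lemma}\label{compare}
Solutions with the same $k$ and aligned starts satisfy $\sup_i|X_i(t)-\tilde X_i(t)|\le\sup_i|x_i-\tilde x_i|$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Keep the particles with $|i|\le n$. Use \eqref{lens} with $\gamma=0$ and the same value $\alpha=a-\sum_{|j|\le n}x_j\omega_j$ for both systems. By alignment, these states tend to $\xi$ and $\tilde\xi$. For the finite systems \eqref{diff} holds at almost all times, so $\max_i|X_i-\tilde X_i|$ is nonincreasing. Now apply Theorem \ref{main}(2).
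\end{proof}

\section{The covariances in the freezing regime}

Theorem \ref{main}(2) shows that the fluctuations around the frozen system are of order $k^{-1/2}$, uniformly in $N$. We now identify them. Let $H_t:=\exp(-\frac t2\partial_z^2)$, that is, $H_tf(z)=E f(z+\ii\sqrt t\,G)$ with $G$ standard normal. This flow on entire functions with real zeros goes back to P\'olya and de Bruijn \cite{dB}.

Let $\xi\in\cC$ with $\gamma=0$. Let $x_i(t)$ be the particles of the solution for $k=\infty$, and put $f_t:=H_tf_\xi$. We shall see that for $t>0$ the $x_i(t)$ are the zeros of $f_t$, and that they are simple. For $0\le s\le t$ define
$$P_{ij}(s,t):=\frac1{f_t'(x_i(t))}\;H_{t-s}\Bigl[\frac{f_s}{\,\cdot-x_j(s)}\Bigr](x_i(t)).$$

\begin{theorem}\label{clt}
Let $\xi^N$ be Bessel states with $\xi^N\to\xi$ and $\gamma(\xi)=0$, and let $k_N\to\infty$ at any speed. Let $X^N$ and $x^N$ solve \eqref{sde} with start $\xi^N$ and the multiplicities $k_N$ and $\infty$. Then, for each $t>0$ and each particle $i$ of $\xi$,
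$$\sqrt{k_N}\,\bigl(X^N_i(t)-x^N_i(t)\bigr)\longrightarrow\sum_j\int_0^tP_{ij}(s,t)\,dB_j(s)\quad\text{in probability.}$$
The limit is centered Gaussian with covariances $\Sigma_{il}(t)=\int_0^t\sum_jP_{ij}(s,t)P_{lj}(s,t)\,ds$.
\end{theorem}

\begin{proof}
Put $\sigma=k_N^{-1/2}$ and $f^N_s(z):=\prod_j(z-X^N_j(s))/(\ii-X^N_j(0))$. This polynomial is affine in each particle, so It\^o's formula has no second order term. With $g^N_{j,s}(z):=f^N_s(z)/(z-X^N_j(s))$ we get
$df^N=-\frac12(f^N)''ds-\sigma\sum_jg^N_{j,s}\,dB_j$, and hence
\begin{equation}\label{duh}
\sigma^{-1}\bigl(f^N_t-H_tf^N_0\bigr)=-\sum_j\int_0^tH_{t-s}\,g^N_{j,s}\;dB_j(s).
\end{equation}
In particular
$$d\log f^N(\ii)=-\tfrac12\bigl(S^2-(1-\sigma^2)S'\bigr)(\ii)\,ds+\sigma\sum_j\frac{dB_j}{X^N_j-\ii}.$$
By Theorem \ref{main}(2) and \eqref{f}, $f^N_s$ converges in probability, uniformly in $s\le t$ and locally uniformly in $z$, to a deterministic function with the zeros $x_j(s)$. The limit is the same for $\sigma=0$.

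Fix $0<\varepsilon<1/(4t)$. Along the frozen limit path, $\im S_s(\ii L)/L$ decreases to $0$ as $L\to\infty$, uniformly in $s\le t$ by Dini's theorem. For a suitable $L$ we thus have $\sum_j|X^N_j(s)-\ii L|^{-2}\le\varepsilon$ for all $s\le t$, with probability tending to one. We normalize the factors of $f^N_s$ at $\ii L$ and use $|1-u|\le\exp(-\re u+|u|^2/2)$. This gives, with probability tending to one,
$$|f^N_s(z)|\le Ce^{\varepsilon|z|^2},\qquad |g^N_{j,s}(z)|\le C\sqrt{\omega(X^N_j(s))}\;e^{\varepsilon|z|^2}.$$
So we may pass to the limit under $H_u$ for $u\le t$. The case $\sigma=0$ identifies the limit of $f^N_s$ as $f_s$. As $\gamma=0$ in the limit, $\sum_{|j|>n}\omega(X_j^N(s))$ tends to $\sum_{|j|>n}\omega(x_j(s))$, which controls the tails in $j$. Hence the stochastic integrals in \eqref{duh} converge in probability in $L^2$ of every disc, and therefore locally uniformly.

Suppose that exactly $n\ge2$ frozen particles meet at a time $t>0$. The sum of their squared distances to their mean has derivative $n(n-1)+o(1)$ near $t$. It vanishes at $t$, so it would be negative shortly before. Thus the zeros of $f_t$ are simple. Now evaluate \eqref{duh} at $X^N_i(t)$. Since $f^N_t(X_i^N(t))=0=H_tf^N_0(x^N_i(t))$, the left side equals $-(f_t'(x_i(t))+o(1))(X^N_i(t)-x^N_i(t))/\sigma$. This proves the claim.
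\end{proof}

\begin{remark}
For $f_\xi$ proportional to $\sin\pi z$, the frozen system rests on $\Z$. From $\sin(\pi z)/z=\frac12\int_{-\pi}^\pi e^{\ii\theta z}d\theta$ we get
$$\Sigma_{ii}(t)=\frac1{2\pi}\int_{-\pi}^\pi\frac{1-e^{-t(\pi^2-\theta^2)}}{\pi^2-\theta^2}\,d\theta\sim\frac{\ln t}{2\pi^2}\qquad(t\to\infty).$$
In units of the local spacing, the variance found in \cite{AV} for the middle particle is asymptotic to $\ln N/(2\pi^2k)$. So the time $t$ plays the role of $N$ here.
\end{remark}

\section{Closing gaps and the Pearcey process}

We finally study two groups of particles near the time at which they meet. Let $\delta\in]0,1/2]$. We consider starting points $x=x^N\in C_N^A$ such that, for some $T=T_N\to\infty$,
\begin{equation}\label{P}
\sum_jx_j^{-2}=T^{-1},\qquad\sum_jx_j^{-3}=0,\qquad\sum_jx_j^{-4}=T^{-4},\qquad\min_j|x_j|\ge T^{1+\delta}.
\end{equation}
The three equations are normalizations. Given any gap of any configuration, they are achieved by putting the origin at the minimum of $u\mapsto\sum_j(x_j-u)^{-2}$ in the gap and then scaling. If the particles lie in a fixed set $\{c\le|x|\le C\}$ before this scaling, then $T$ is of order $N^{1/2}$, the scaling factor is of order $N^{3/4}$, and the inequality holds for every $\delta<1/2$ and large $N$. The simplest example has $N/2$ particles at each of the points $\pm N^{3/4}$.

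We choose labels with $x_0>0>x_1$, let $X$ solve \eqref{sde}, and put
$$Z^N_i(t):=X_i(T+t)+(T+t)\sum_jx_j^{-1}\qquad(t\ge-T).$$

\begin{theorem}\label{pearcey}
For each $k\in]0,\infty]$ there is a family $(Z_i(t))_{i\in\Z,\,t\in\R}$ of continuous real processes with the following property. For all starting points with \eqref{P} and all multiplicities $k_N\to k$, the processes $(Z_i^N)_{i\in\Z}$ converge jointly in law to $(Z_i)_{i\in\Z}$, locally uniformly in $t$. After each fixed time, the $Z_i$ are the particles of a solution of \eqref{eqX}, \eqref{eqS} with $\gamma=0$.
\end{theorem}

We call $Z$ the \emph{Pearcey$_\beta$ process}, where $\beta=2k$. For the proof we use Theorem \ref{main} to obtain limit points, which are solutions on the whole time axis. They all have the same profile in the remote past, and a maximum principle then shows that they coincide.

The process $Z^N$ has the form \eqref{lens} with $\alpha=-\sum_jx_j^{-1}$ and $\gamma=0$, started at time $-T$. We denote its states by $\Xi^N_t$ and its Stieltjes transforms by $S_t$. For negative times we write $r=-t$. By \eqref{P} and the geometric series,
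$$W(w):=S_{-T}(Tw)=w+h(w)/T,$$
where $h$ is real on the real axis and, for $|w|\le T^\delta/2$,
$$h(w)=w^3\bigl(1+O(|w|T^{-\delta})\bigr),\qquad h'(w)=3w^2\bigl(1+O(|w|T^{-\delta})\bigr).$$
The characteristics of the equation $\partial_tS=SS'$ are
$$z(r,w):=Tw-(T-r)W(w)=rw-(1-r/T)h(w).$$
For fixed $w$ with $\im w>0$ we put
$$v:=\im W(w)>0,\qquad\eta(r):=\im z(r,w),\qquad \mathcal E_t:=\eta(r)\bigl(S_t(z(r,w))-W(w)\bigr).$$

\begin{lemma}\label{char}
Let $r_0\le T$ and $\Theta:=v\,\eta(r_0)>0$. Let $\zeta$ be a stopping time, and assume that up to the time $\zeta\wedge(-r_0)$ all particles have distance at least $\rho(r)$ from $z(r,w)$, where $\rho$ is deterministic and $\int_{r_0}^Tv\,dr/\rho(r)\le A$. If $C(A+\sqrt A)\le K\le\Theta/2$, then
$$P\bigl(|\mathcal E_t|\ge K\text{ for some }t\le\zeta\wedge(-r_0)\bigr)\le e^{-cK^2/A}.$$
The constants depend only on $\sigma_0$.
\end{lemma}

\begin{proof}
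We have $\mathcal E_{-T}=0$ and $d\eta=-v\,dt$. By \eqref{eqS},
$$d\mathcal E=\mathcal E\Bigl(S'-\frac v\eta\Bigr)dt+\frac{\sigma^2-1}2\,\eta S''\,dt-\sigma\eta\sum_j\frac{dB_j}{(Z^N_j-z)^2}.$$
We stop when $|\mathcal E|=K$, so that $\im S\le2v$. By \eqref{Sfacts}, $\re S'-v/\eta\le|\mathcal E|/\eta^2$. Moreover, both $\eta|S''|/2$ and $\eta^2\sum_j|Z^N_j-z|^{-4}$ are at most $2v/\rho$. We also have $\int\eta^{-2}dt\le1/\Theta$. It\^o's formula for $(|\mathcal E|^2+A)^{1/2}$ now gives
$$|\mathcal E_t|\le K^2/\Theta+C'(A+\sqrt A)+M_t$$
with a martingale $M$ such that $\langle M\rangle\le2\sigma^2A$. For $C=4C'$, reaching $K$ requires $M_t\ge K/4$. The exponential martingale inequality gives the claim.
\end{proof}

We next show that most of the gap stays empty. Fix $\theta\in]0,1[$; constants may now also depend on $\theta$ and $\delta$. Put
$$w_r:=\min\bigl(\theta\sqrt{r/3},\ (rT)^{\delta/4}\bigr)\qquad(1\le r\le T).$$
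Let $\zeta$ be the first time $t=-r$ at which a particle lies in $[z(r,-w_r),z(r,w_r)]$. By \eqref{P}, this interval is empty at $r=T$.

\begin{lemma}\label{gap}
There is $c>0$ such that $P(\zeta\le-\tau)\le e^{-\tau^c}$ for all large $\tau$ and $N$.
\end{lemma}

\begin{proof}
We have $w_r\le T^{\delta/2}$, and $w_r/w_{r_0}\ge(r/r_0)^{\delta/4}$ for $r\ge r_0$. Since $\theta<1$, for large $r$ and $|w|\le w_r+1$,
\begin{equation}\label{dz}
\re\partial_wz(r,w)\ge cr,\qquad|\partial_wz(r,w)|\le2r .
\end{equation}
Let $r_0$ be large, $y:=r_0^{-3/5}$, and $w:=\pm w_{r_0}+\ii y$. For $r\ge r_0$ we then have $v\asymp y$, $\eta(r)\asymp ry$, and $|z(r,w)-z(r,\pm w_{r_0})|\le C\eta(r)$. Up to time $\zeta$, the distance of $z(r,w)$ from the particles is at least $\eta(r)$, and by \eqref{dz} at least $cr(w_r-w_{r_0})-C\eta(r)$. So we may take $\rho(r)=c'r(y+w_r-w_{r_0})$. With $r=r_0e^u$ and $w_{r_0}\ge1$,
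$$\int_{r_0}^T\frac{v\,dr}{\rho(r)}\le C\int_0^\infty\frac{y\,du}{y+e^{\delta u/4}-1}\le Cr_0^{-3/5}\ln r_0=:A .$$
As $\Theta\asymp r_0^{-1/5}$, Lemma \ref{char} applies with $K=\Theta/2$. Outside an event of probability $\exp(-cr_0^{1/5}/\ln r_0)$ we get
\begin{equation}\label{small}
\im S_t(z(r,w))\le2v\le Cr_0^{-3/5}\quad\text{for all }t\le\zeta\wedge(-r_0).
\end{equation}

We require \eqref{small} for both signs and all $r_0=n^{2/3}\in[\tau/2,T]$, $n\in\mathbb N$. The exceptional probabilities have sum at most $e^{-\tau^c}$. Suppose that $\zeta=-r\le-\tau$, and let $r_0$ be the largest of these values with $r_0\le r$. Then $r-r_0\le Cr^{-1/2}$, and so $r(w_r-w_{r_0})\le C$. The particle at $z(r,\pm w_r)$ is therefore within distance $C\eta(r)$ of $z(r,w)$. Hence $\im S_\zeta(z(r,w))\ge c/\eta(r)\ge cr^{-2/5}$, which contradicts \eqref{small}.
\end{proof}

For $N\to\infty$ we have $W(w)\to w$ and $z(r,w)\to rw-w^3$. The latter function maps $\{w:\im w>0,\ r>3(\re w)^2-(\im w)^2\}$ conformally onto the upper half plane. Let $W_r$ be its inverse, and put
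$$\varrho_r(x):=\frac1\pi\im W_r(x+\ii0),\qquad n_r(x):=\Bigl|\int_0^x\varrho_r(u)\,du\Bigr| .$$
The even function $\varrho_r$ vanishes for $|x|\le e_0r^{3/2}$, where $e_0:=2/3^{3/2}$. Beyond this point, $\pi\varrho_r(8u^3-2ru)=\sqrt{3u^2-r}$ for $u\ge\sqrt{r/3}$. Hence $\varrho_r(x)=r^{1/2}\varrho_1(xr^{-3/2})$. The function $\varrho_1$ is increasing on $[e_0,\infty[$, has a square root zero at $e_0$, and grows like $x^{1/3}$. Consequently
\begin{equation}\label{dens}
\varrho_r(x)\ge c\,\min\bigl(r^{-1/6}n_r(x)^{1/3},\ n_r(x)^{1/4}\bigr).
\end{equation}
We put $\kappa:=(3\theta-\theta^3)/3^{3/2}$, which increases to $e_0$ for $\theta\to1$.

\begin{lemma}\label{limit}
The processes $\Xi^N$ are tight on each compact time interval. Every limit point $\Xi=(Z,m)$ has $\gamma=0$ and is a solution after each fixed time. With a probability which tends to $1$ for $\tau\to\infty$, it satisfies for all $r\ge\tau$:
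\begin{enumerate}
\item[\rm(a)] $Z_0(-r)\ge\kappa r^{3/2}$ and $Z_1(-r)\le-\kappa r^{3/2}$;
\item[\rm(b)] $S_{-r}(\ii L)-W_r(\ii L)\to0$ for $L\to\infty$;
\item[\rm(c)] for each $x\in\R$, the number of particles between $0$ and $x$ at time $-r$ differs from $n_r(x)$ by at most $(r+|x|)^{1/100}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon:=1/200$ and let $\tau$ be large. Fix $r_0\ge\tau$ and $w$ with $\im w>0$. Put $\ell:=r_0+|w|$, and assume that $\lim_N\Theta>2\ell^{\varepsilon/2}$. For $r\le r_1:=C\ell^{4/\delta}$ we use $\rho(r)=\eta(r)$. This range contributes at most $\ln(1+r_1v^2/\Theta)\le C\ln\ell$ to $\int v\,dr/\rho$. For $r\ge r_1$ we have $|z(r,w)|\le3r\ell$, whereas up to time $\zeta$ all particles have modulus at least $crw_r\ge cr^{1+\delta/4}$. So here $\rho(r)=c'r^{1+\delta/4}$ is admissible, and the contribution is bounded. Lemma \ref{char} with $A=C\ln\ell$ gives, for all large $N$,
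\begin{equation}\label{point}
P\bigl(\zeta>-\tau,\ |\mathcal E_t|\ge\ell^{\varepsilon/2}\text{ for some }t\le-r_0\bigr)\le\exp(-\ell^{\varepsilon/2}).
\end{equation}

We first take $r_0=\tau$ and $w=\ii y$ with $y\ge1$. By \eqref{point} and Lemma \ref{gap}, for large $N$ the state $\Xi^N_{-\tau}$ lies in
$$\bigl\{\xi:\ x_0\ge0\ge x_1,\ |S(\ii(\tau y+y^3))|\le3y\bigr\}$$
except with a probability which is small for large $\tau$, uniformly in $y$. This set is compact by \eqref{Sfacts} and Lemma \ref{top}, and $\gamma\le3/y^2$ on it. Given a compact time interval, we choose first $\tau$ and then $y$ large. The Markov property and Theorem \ref{main}(2) give tightness. Letting $y\to\infty$, we see that a limit point has $\gamma(\Xi_{-\tau})=0$ with probability close to $1$. On this event it is a solution after time $-\tau$ by Theorem \ref{main}(2), and $\gamma$ stays zero. Letting $\tau\to\infty$ proves the first two assertions.

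Property (a) follows from Lemma \ref{gap}, as $z(r,\pm w_r)\to\pm\kappa r^{3/2}$. Next we apply \eqref{point} to a net of pairs $(r_0,w)$ with local mesh $\ell^{-10}$. The sum of the bounds over the net tends to $0$ for $\tau\to\infty$. We pass to the limit $N\to\infty$ for finitely many pairs at a time, and interpolate in $w$ by means of $|S'|\le\im S/\im z$. Thus, with probability tending to $1$, for all $r\ge\tau$ and $\im z>0$,
\begin{equation}\label{law}
\im z\,\im W_r(z)\ge(r+|z|)^\varepsilon\quad\Longrightarrow\quad\im z\,|S_{-r}(z)-W_r(z)|\le(r+|z|)^\varepsilon .
\end{equation}
This gives (b).

For (c) we may assume that $x$ is not a particle. Let $H:=r^{3/2}+|x|$, and let $\Gamma$ be the polygon through $0$, $\ii H$, $x+\ii H$, $x$. The difference in (c) has modulus $\pi^{-1}|\im\int_\Gamma(S_{-r}-W_r)\,dz|$. On the top side $\im z\,\im W_r\ge cH^{4/3}$. On each vertical side $\im z\,\im W_r$ increases with the height, and it equals $(3H)^\varepsilon$ at some height $\eta_*\ge1/H$. By \eqref{law}, the part of $\Gamma$ above these two points contributes $O(H^\varepsilon\ln H)$. Below them we use Pleijel's estimate: for $\phi=S_{-r}$ and $\phi=W_r$, and for $u=0,x$,
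$$\Bigl|\int_0^{\eta_*}\re\phi(u+\ii y)\,dy-\eta_*\re\phi(u+\ii\eta_*)\Bigr|\le C\eta_*\im\phi(u+\ii\eta_*).$$
For a single pole this is the inequality $\vartheta-\sin\vartheta\cos\vartheta\le C\sin^2\vartheta$ on $[0,\pi/2]$, and the general case follows by integration. By \eqref{law} at $u+\ii\eta_*$, the lower parts of $\Gamma$ contribute $O(H^\varepsilon)$. As $H\le(r+|x|)^{3/2}$, (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pearcey}]
Let $\Xi$ and $\tilde\Xi$ be limit points for the same $k$, possibly coming from different sequences of starting points. By (c) all their entries are finite. We have to show that $Z$ and $\tilde Z$ have the same law. We choose their states at time $-\tau^2$ independently, and drive both by the same Brownian motions from then on. With probability tending to $1$ for $\tau\to\infty$, both satisfy (a)--(c) for $\tau\le r\le\tau^2$. We work on this event and put $v_i:=Z_i-\tilde Z_i$.

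Let $|i|\ge r$. By (a) and (c), both $Z_i(-r)$ and $\tilde Z_i(-r)$ are $O(|i|^{3/2})$, they have the same sign, and $n_r$ has the value $|i|+O(|i|^{3/200})$ at both points. By \eqref{dens}, $\varrho_r\ge c|i|^{1/6}$ between them. Hence, for large $\tau$,
\begin{equation}\label{far}
|v_i(-r)|\le|i|^{-1/7}\le\tau^{-1/7}\qquad(|i|\ge r).
\end{equation}
Together with (b) this shows that the two states are aligned. So $v_i'$ is given by \eqref{diff} for almost all $t\in[-\tau^2,-\tau]$.

Now let $|i|<r$, and put $\lambda:=e_0-\kappa$. We have $n_r((e_0+\lambda)r^{3/2})\ge2c_0\lambda^{3/2}r^2$ with an absolute constant $c_0>0$. By (a) and (c), for large $\tau$ there are at least $c_0\lambda^{3/2}r^2$ labels $j$ with $|j|\ge r$ such that $|Z_i-Z_j|$ and $|\tilde Z_i-\tilde Z_j|$ are both at most $2\lambda r^{3/2}$. We fix $\theta$ so close to $1$ that $c_0\lambda^{-1/2}\ge16$. Then
\begin{equation}\label{rate}
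\sum_{|j|\ge r}\frac1{(Z_i-Z_j)(\tilde Z_i-\tilde Z_j)}\ge\frac4r\qquad(|i|<r).
\end{equation}

Consider $V(t):=\sup_i(v_i(t)-\tau^{-1/7})^+$ on $[-\tau^2,-\tau]$. By \eqref{far}, it is a maximum of finitely many absolutely continuous functions. If it is positive, it is attained at a label with $|i|<r$. For this label all terms in \eqref{diff} have the same sign, and \eqref{far}, \eqref{rate} give $V'\le-4V/r$ almost everywhere. As $V(-\tau^2)\le C\tau^3$, we obtain $V(-\tau)\le C/\tau$. The same argument applies to $-v_i$. Thus $\sup_i|v_i(-\tau)|\le2\tau^{-1/7}$, and by Lemma \ref{compare},
$$\sup_{t\ge-\tau}\,\sup_i|Z_i(t)-\tilde Z_i(t)|\le2\tau^{-1/7}.$$
Letting $\tau\to\infty$ shows that the laws of $Z$ and $\tilde Z$ agree.
\end{proof}

\begin{remark}
By universality, $Z$ can be computed from the example with two starting positions. For $k=1$ it is therefore the Pearcey process of \cite{BH}, \cite{TW}, up to scaling. For $k=\infty$ we apply $H_{T+t}$ to $(1-z^2/T^3)^{T^2/2}$, where $T=\sqrt N$. Up to a factor without zeros, the result is
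$$\int_\R\Bigl(1+\frac{y^2}T\Bigr)^{T^2/2}\exp\Bigl(-\frac{T^2y^2-2\ii Tzy}{2(T+t)}\Bigr)dy\;\longrightarrow\;\int_\R e^{-y^4/4+ty^2/2+\ii zy}\,dy .$$
So the frozen Pearcey process consists of the zeros of the Pearcey integral. They take the place which the zeros of the Hermite polynomials have in \cite{AV}.
\end{remark}

\end{document}
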